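\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\cP}{\mathcal{P}}

\title{On the failure of manifold structure in collapsed limit spaces\\ with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $m\ge 6$ we construct a sequence of closed Riemannian manifolds, with bounded diameter and a uniform two-sided Ricci curvature bound, whose Gromov-Hausdorff limit has no non-empty open subset homeomorphic to a manifold. The limit is nowhere locally contractible and its singular part is dense. This extends the theorem of Hupp-Naber-Wang from lower to two-sided Ricci bounds. The proof inserts Schwarzschild metrics along closed geodesics of a conformal metric, and uses the inserted pieces as mirrors to produce further closed geodesics.
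\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{limit space with bounded Ricci curvature} is a pointed-Gromov-Hausdorff limit $X$ of complete $m$-dimensional Riemannian manifolds $(M_i,p_i,g_i)$ satisfying
\begin{align}\label{bound}
|Rc_{g_i}|\ \le\ K.
\end{align}
Its \emph{regular part} $\mathcal R$ consists of the points at which all tangent cones are one and the same Euclidean space, and $\mathcal S=X\setminus\mathcal R$ is its \emph{singular part}. The sequence is \emph{non-collapsing} if the volume of $B(p_i,1)$ stays away from zero.

In the non-collapsing case, $\mathcal R$ is an open dense $C^{1,\alpha}$ manifold \cite{And90,ChCo97}, it is strongly convex \cite{CN12}, and $\mathcal S$ has codimension at least four \cite{ChN15}. Li-Li-Wang \cite{LLW} and Huang-Li-Wang \cite{HLW} obtained the same picture for Ricci shrinkers, and more generally for a moduli space $\mathcal M_m(F,K;V_0)$ defined by a two-sided Bakry-\'Emery Ricci bound and a volume lower bound $V_0$. See also \cite{LW26} for tangent flows of Ricci flows.

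For collapsing sequences, the general results use only the lower Ricci bound. There is an integer $k$, the \emph{dimension} of $X$, such that almost every point has tangent cone $\R^k$. The set of such points is almost everywhere convex and weakly convex \cite{CN12,HLW,Deng}, and by recent work of Ren \cite{Ren} it is all of $\mathcal R$. These results leave a basic question unanswered: \emph{under the two-sided bound \eqref{bound}, is a collapsed limit a manifold on an open dense set?}

The answer is yes if the sectional curvature is bounded \cite{Fuk88}. There are also $\ep$-regularity and structure theorems for Einstein four-manifolds with controlled $L^2$ curvature \cite{CT06,SZ24}, and for bounded Ricci curvature when the local fundamental groups have maximal nilpotency rank \cite{NZ16}. With only a lower Ricci bound, the corresponding problem \cite[Section 3]{Nab20} was answered negatively by Hupp-Naber-Wang \cite{HNW}; see \cite{Zhou} for further examples. Those constructions rely on very large positive Ricci curvature at small scales. To our knowledge the two-sided case has remained open. We settle it for $m\ge 6$.

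\begin{thm}[A limit with no manifold points]\label{main}
For every $\ep>0$ there is a sequence of closed connected Riemannian $6$-manifolds $(M_i,g_i)$ with
\begin{align*}
-\ep\, g_i\ \le\ Rc_{g_i}\ \le\ (3+\ep)\,g_i,
\end{align*}
converging in the Gromov-Hausdorff topology to a compact space $X$, such that $d_{GH}(X,S^4)\le\ep$ and, for every non-empty open $U\subset X$, the image of
$H_2(U;\Z)\to H_2(X;\Z)$
has infinite rank.
\end{thm}

\begin{cor}\label{cor}
Let $m\ge 6$ and $4\le k\le m-2$. There is a sequence of closed $m$-manifolds with $|Rc|\le 1$ and uniformly bounded diameter whose limit $X$ has dimension $k$ and the following properties.
\begin{enumerate}
\item No non-empty open subset is contractible in $X$. In particular, none is homeomorphic to a manifold, with or without boundary, or to an orbifold or a polyhedron.
\item The singular part $\mathcal S$ is dense.
\end{enumerate}
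\end{cor}

\begin{remark}
With zero potential and suitable $F$ and $K$, these manifolds satisfy every condition defining $\mathcal M_m(F,K;V_0)$ in \cite{HLW} except the volume lower bound. So without that bound the regular part can have empty interior. The manifolds are not Einstein and are not constructed to be Ricci shrinkers; see Section 5.
\end{remark}

The plan of inserting topology at smaller and smaller scales comes from \cite{HNW}. Under \eqref{bound} it meets two new difficulties.

First, every small bubble has to be Ricci-flat. We use the Riemannian Schwarzschild metric, as Anderson did in his almost Ricci-flat surgeries on tori \cite{And92}. To keep bubbles of many sizes visible in the limit, we fill in different long circles of one very small $2$-torus, as in Dehn filling \cite{And06}. This reduces the problem to static metrics $h+V^2d\tau^2$ over $4$-manifolds with boundary $\{V=0\}$.

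Second, bubbles cannot be placed at will. Heuristically, a small Schwarzschild bubble is in equilibrium only at a critical point of $V$, and there are none near an earlier bubble. We therefore insert the Schwarzschild metric along a closed \emph{curve}. The equilibrium condition is then that the curve be a geodesic of $V^4h$. This condition is familiar from the theory of thin black strings \cite{EHNO}; compare also Hintz's gluing of small black holes along timelike geodesics \cite{Hintz}.

It remains to find a closed geodesic through any given open set, at an arbitrarily small cost in Ricci curvature. For this we use the fact that an inserted tube reflects geodesics, much as the centres do in the second species orbits of \cite{BM00}. Finitely many auxiliary tubes suffice to steer a geodesic to the target and to close it up.

Section 2 introduces static spaces and solves a linear problem on the Schwarzschild metric. Section 3 contains the gluing and the reflection. In Section 4 we produce the closed geodesics and prove Theorem \ref{main} and Corollary \ref{cor}. Our conventions are as follows:
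\begin{enumerate}
\item $S^4$ is the unit sphere, and $d\Omega^2$ is the metric of the unit $S^2$;
\item $y\in\R^3$ is written as $y=r\omega$ with $\omega\in S^2$, and $dr\,dx=\frac12(dr\otimes dx+dx\otimes dr)$;
\item constants $C$ may depend on the space and the curve being modified, but not on the gluing parameters $\delta$ and $\mu$.
\end{enumerate}

\section{Background}

\subsection{Static spaces and their modifications}

\begin{defn}
A \emph{static space} $(\Sigma,h,V)$ consists of the following data. The set $\Sigma\subset S^4$ is the complement of finitely many open tubular neighborhoods of embedded circles, with disjoint closures. On the interior $\Sigma^\circ$ we are given a smooth metric $h$ and a smooth function $V>0$, and we put
\begin{align*}
g\ =\ h+V^2d\tau^2\quad\text{on }\Sigma^\circ\times\R .
\end{align*}
For each boundary component $H$ we require a number $T_H>0$ with the following property. If $\tau$ is taken modulo $T_H$ over a collar of $H$ and the circles over $H$ are collapsed to points, then $g$ becomes a smooth metric on $D^2\times H$, with $2\pi\tau/T_H$ the polar angle of $D^2$.
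\end{defn}

The periods $T_H$ need not agree. The length metric $d_h$ extends to $\Sigma$ and induces its usual topology, the volume of $h$ is finite, and $V\le C\,d_h(\cdot,\partial\Sigma)$. Our first static space is the round $S^4$ with $V=1$, for which $0\le Rc_g\le 3g$.

A static space will carry a finite union $\cP\subset\Sigma^\circ$ of smoothly embedded $2$-spheres, called \emph{protected}. They record the topology already created.

\begin{defn}\label{mod}
An \emph{$\eta$-modification} of $(\Sigma,h,V)$ is a static space $(\Sigma',h',V')$, where $\Sigma'$ is obtained from $\Sigma$ by removing finitely many further tubes (possibly none) away from $\cP$, such that:
\begin{itemize}
\item[(a).] $h'\ge e^{-\eta}h$, and $h'=h$ near $\cP$.
\item[(b).] $\Sigma'$ is $\eta$-dense in $\Sigma$, and $|d_{h'}-d_h|\le\eta$ on $\Sigma'\times\Sigma'$.
\item[(c).] If $\lambda\ge0$ and the eigenvalues of $Rc_g$ lie in $[-\lambda,3+\lambda]$, then those of $Rc_{g'}$ lie in $[-\lambda-\eta,3+\lambda+\eta]$.
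\end{itemize}
We say that something can be achieved by a \emph{fine modification} if it can be achieved by an $\eta$-modification for every $\eta>0$.
\end{defn}

A finite succession of fine modifications is a fine modification. A $C^\infty$-small change of $V$, compactly supported in $\Sigma^\circ$, is one example.

\subsection{Static spaces as collapsed limits}

\begin{prop}\label{fill}
Let $(\Sigma,h,V)$ be a static space with the eigenvalues of $Rc_g$ in $[-\lambda,3+\lambda]$, where $\lambda\ge0$. Then $(\Sigma,d_h)$ is a Gromov-Hausdorff limit of closed connected $6$-manifolds whose Ricci eigenvalues lie in $[-\lambda-o(1),3+\lambda+o(1)]$.
\end{prop}

\begin{proof}
For small $\nu>0$ consider the torus $\R^2/\nu\Z^2$ with coordinates $(\tau,\tau')$. For each boundary component $H$, the lattice vector $v_H=\nu(\lfloor T_H/\nu\rfloor,1)$ is primitive and tends to $(T_H,0)$ as $\nu\to0$. Choose matrices $A_H\to I$ with $A_Hv_H=(T_H,0)$. Using fixed cutoff functions, choose $A:\Sigma\to GL_2(\R)$ equal to $A_H$ on a fixed collar of each $H$, with $A\to I$ smoothly. On $\Sigma^\circ\times\R^2/\nu\Z^2$ take the metric
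\begin{align*}
h+V^2(A_{11}d\tau+A_{12}d\tau')^2+(A_{21}d\tau+A_{22}d\tau')^2,
\end{align*}
and collapse the circles in the direction $v_H$ over $H$.

The lattice $A_H(\nu\Z^2)$ has a basis $(T_H,0),(\alpha,\beta)$ with $\beta\ne0$. So over the collar the resulting space is the quotient of the Riemannian product $(D^2\times H,g)\times\R$ by the isometry that shifts $\tau$ by $\alpha$ and translates $\R$ by $\beta$. This action is free, and we obtain a smooth closed Riemannian manifold. Over the collars it is locally isometric to $g+d\tau'^2$. Elsewhere its lift converges smoothly to that metric. This gives the Ricci bound. The projection to $\Sigma$ is a Riemannian submersion over $\Sigma^\circ$ with fibers of diameter $O(\nu)$, which gives the convergence.
\end{proof}

\subsection{A linear problem on the Schwarzschild metric}

The Schwarzschild metric of mass $\mu>0$ is
\begin{align*}
g_\mu=w\,d\tau^2+h_\mu,\qquad h_\mu=w^{-1}dr^2+r^2d\Omega^2,\qquad w=1-\frac{2\mu}{r},\qquad r\ge2\mu .
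\end{align*}
With $\tau$ of period $8\pi\mu$, it is a smooth Ricci-flat metric on $N=\R^2\times S^2$. The function $r-2\mu$ is a smooth coordinate for the squared distance to the origin of $\R^2$. The components of
\begin{align*}
Y=(r-\mu)\,\omega
\end{align*}
are smooth and harmonic, since $(r^2w)'=2(r-\mu)$.

In the rest of this subsection $\mu=1$. Let $P=ds^2+g_1$ on $\R\times N$, and let $Rc'$ be the linearization of the Ricci tensor at $P$. For a function $u$ on $\R\times N$ and a $1$-form $A$ on $N$, the standard variation formula gives
\begin{align}
Rc'\big(u\,(2g_1-4ds^2)\big)&=(\Delta u)(2ds^2-g_1)-6\,d(\partial_su)\,ds,\label{lin1}\\
Rc'(A\,ds)&=\tfrac12(d^*dA)\,ds.\label{lin2}
\end{align}
Call a symmetric $2$-tensor on $\R\times N$ \emph{invariant} if it is smooth, independent of $s$ and $\tau$, and preserved by $\tau\mapsto-\tau$.

\begin{lem}\label{linear}
Let $E$ be an invariant tensor with $\operatorname{div}E=\frac12d\operatorname{tr}E$. Assume that for large $r$ its components in the coordinates $(s,\tau,y)$ are smooth functions of $(1/r,\omega)$, up to $1/r=0$. Assume also that $E$ has one of the following types, where $v\in\R^3$ and $\Theta=\la v,\omega\ra$:
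\begin{itemize}
\item[(i)] $E$ is preserved by $O(3)$ and by $s\mapsto-s$;
\item[(ii)] $E=J\,ds$ with $J=j(r)\Theta\,dr+l(r)\,d\Theta$;
\item[(iii)] $E=d\la v,Y\ra^2$.
\end{itemize}
Then $Rc'(k)=E$ has an invariant solution $k$ such that
\begin{align}\label{growth}
|\partial^i(k-k_\infty)|=O(r^{1-i})\quad\text{for all }i\ge0\text{ as }r\to\infty,
\end{align}
where the components of $k_\infty$ are homogeneous quadratic polynomials in $y$. The solution is $O(3)$-equivariant, and it is linear in $v$ in case (ii) and quadratic in $v$ in case (iii).
\end{lem}

\begin{proof}
(i) Solve $2\Delta\varphi=E_{ss}$ by
\begin{align*}
\varphi'=\frac{1}{2r^2w}\int_2^r E_{ss}\,\rho^2d\rho .
\end{align*}
Then $\varphi$ is smooth and $\varphi=cr^2+O(r)$. By \eqref{lin1}, subtracting $Rc'(\varphi(2g_1-4ds^2))$ reduces us to the case that $E$ is a tensor on $N$. Now $T=E-\frac12(\operatorname{tr}E)g_1$ is divergence-free, and we must realize it as a linearized Einstein tensor.

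The metric $e^{2\psi}Wd\tau^2+W^{-1}dr^2+r^2d\Omega^2$, with $W=w-2M(r)/r$, has Einstein tensor satisfying $G^\tau_\tau=-2M'/r^2$ and $G^r_r-G^\tau_\tau=2W\psi'/r$. Accordingly, we solve
\begin{align*}
M'=-\tfrac12r^2T^\tau_\tau,\quad M(2)=0,\qquad \psi'=\frac{r}{2w}(T^r_r-T^\tau_\tau),
\end{align*}
and set
\begin{align*}
k=\Big(2\psi-\frac{2M}{rw}\Big)w\,d\tau^2+\frac{2M}{rw}\,w^{-1}dr^2 .
\end{align*}
A tensor of this diagonal form is smooth on $N$ precisely when its two orthonormal components are smooth in $r$ and agree at $r=2$. Smoothness of $T$ gives $T^r_r=T^\tau_\tau$ at $r=2$, so $\psi$ is smooth. We choose $\psi(2)$ to make the two components of $k$ agree there. The linearized Einstein tensor of $k$ differs from $T$ by a divergence-free tensor of the form $e(r)d\Omega^2$, and such a tensor vanishes. Finally $M=c'r^3+O(r^2)$, $\psi=c''r^2+O(r)$ and $r^2dr^2=\la y,dy\ra^2$. These expansions may be differentiated, which gives \eqref{growth}.

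(ii) The divergence condition says $d^*J=0$. Put $A=r^2j\Theta\,dr$, which is smooth because $J$ is. Since $\Delta_{S^2}\Theta=-2\Theta$, the $dr$ component of $\frac12d^*dA$ is $j\Theta$. Thus $\frac12d^*dA-J$ is a co-closed form $\tilde l(r)d\Theta$, hence zero. By \eqref{lin2} we may take $k=A\,ds$. Its leading term is a multiple of $\la v,y\ra\la y,dy\ra\,ds$.

(iii) Let $|v|=1$, and take polar coordinates $(\theta,\phi)$ about $v$. Write
\begin{align*}
g_1=q+w\,d\tau^2+r^2\sin^2\theta\,d\phi^2,\qquad q=w^{-1}dr^2+r^2d\theta^2 .
\end{align*}
The Weyl coordinates $\varpi=r\sqrt w\sin\theta$ and $z=(r-1)\cos\theta=\la v,Y\ra$ are conjugate harmonic functions for $q$. A conformal change of $q$ preserves the vanishing of the Ricci tensor in the $\tau$ and $\phi$ directions, and the warped product formulas give
\begin{align*}
Rc'(2\nu q)=-(\Delta_q\nu)\,q+\varpi^{-1}\big(2\,d\nu\,d\varpi-\la d\nu,d\varpi\ra q\big).
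\end{align*}
For $\nu=-\varpi^2/4$ the right side is $|d\varpi|^2q-d\varpi^2=dz^2$. In terms of the rotation field $L=v\times y$, this solution is
\begin{align*}
k=-\tfrac12w\,\big(|L|^2h_1-L^\flat\otimes L^\flat\big).
\end{align*}
This expression is smooth on $N$, quadratic in $v$, and satisfies \eqref{growth}.
\end{proof}

\section{Drilling along closed geodesics}

From now on, a \emph{geodesic} of a static space always means a geodesic of the conformal metric $V^4h$ on $\Sigma^\circ$. Its angles are those of $h$. In this section we fix an embedded closed geodesic $\gamma$ disjoint from $\cP$.

\subsection{The model metric near a geodesic}

Let $(x,z)$ be Fermi coordinates of $V^4h$ along $\gamma$, with respect to a parallel normal frame. Then
\begin{align*}
V^4h=dx^2+|dz|^2+O(|z|^2),\qquad \log V=a(x)+e^{-3a(x)}\la b(x),z\ra+O(|z|^2),
\end{align*}
which defines $a$ and $b$. Introduce $y$ by
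\begin{align*}
z=e^{3a}\big(y+3\la b,y\ra y-\tfrac32|y|^2b\big).
\end{align*}
Differentiation gives $|dz|^2=e^{6a+6\la b,y\ra}(|dy|^2+6a'r\,dr\,dx)+O(r^2)$. Therefore
\begin{align}\label{normal}
g=e^{-4u}dx^2+e^{2u}\big(d\tau^2+|dy|^2+6a'r\,dr\,dx\big)+O(r^2),\qquad u=a+\la b,y\ra .
\end{align}
This normal form is where the geodesic equation enters. All constructions below are $O(3)$-equivariant, so they are not affected by the holonomy of the frame.

\begin{lem}\label{model}
There is $\delta_0>0$ such that, for small $\mu>0$, there is a static metric $\hat G_\mu$ on $\{2\mu\le r\le\delta_0\}$, smooth at $r=2\mu$ for the period $8\pi\mu$, with the following properties.
\begin{enumerate}
\item $|Rc(\hat G_\mu)|\le Cr$.
\item $\hat G_\mu$ differs from $e^{-4a}dx^2+e^{2a}g_\mu$ by a relative error at most $Cr$. For $r\ge3\mu$, its coordinate derivatives satisfy $|\partial\hat G_\mu|\le C(1+\mu r^{-2})$.
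\item As $\mu\to0$, $\hat G_\mu$ converges smoothly on compact subsets of $\{r>0\}$ to a static metric $\hat G_0$. This metric is smooth across $r=0$, and $\hat G_0-g=O(r^2)$.
\item Centered at any point of $\gamma$, the rescaled metrics $\mu^{-2}\hat G_\mu$ converge smoothly to a constant multiple of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Guided by \eqref{normal}, we start from
\begin{align}\label{G}
G_\mu=e^{-4u}dx^2+e^{2u}\big(g_\mu+6a'r\,dr\,dx\big),\qquad u=a(x)+\la b(x),Y\ra .
\end{align}
It is smooth at $r=2\mu$. Fix $x_0$. After dividing the metric by $e^{2a(x_0)}$ and replacing $x$ by $e^{-3a(x_0)}x$, the form \eqref{G} is unchanged and $a(x_0)=0$. Put $x=x_0+\mu s$ and rescale $(\tau,y)$ by $\mu$.

\emph{\textbf{Step 1: The first order.}} On compact subsets of $\R\times N$,
\begin{align*}
\mu^{-2}G_\mu=P+\mu\Big[\big(a's+\la b,Y\ra\big)(2g_1-4ds^2)+6a'r\,dr\,ds\Big]+O(\mu^2),
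\end{align*}
with $a'$ and $b$ evaluated at $x_0$. The first term in brackets is annihilated by $Rc'$, by \eqref{lin1}. The second is the Lie derivative of $P$ along $\frac32a'r^2\partial_s$, so it is annihilated too. Hence
\begin{align*}
Rc(\mu^{-2}G_\mu)=\mu^2E+O(\mu^3).
\end{align*}

\emph{\textbf{Step 2: The second order.}} The lower order terms vanish for every $x_0$, and a translation in $s$ amounts to changing $x_0$ by $O(\mu)$. So $E$ is independent of $s$, and it is an invariant tensor. The leading term of the contracted Bianchi identity is $\operatorname{div}E=\frac12d\operatorname{tr}E$. For large $r$, the coefficient of $\mu^i$ in $\mu^{-2}G_\mu$ is $r^i$ times a smooth function of $(1/r,s/r,\omega)$. Therefore $E$ has the behavior at infinity required in Lemma \ref{linear}.

The tensor $E$ is a linear combination of universal tensors, with coefficients
\begin{align*}
a'',\ (a')^2;\qquad b_i',\ a'b_i;\qquad b_ib_j .
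\end{align*}
Since the jets of $a$ and $b$ are arbitrary, each part satisfies the divergence condition separately. The ansatz \eqref{G} is equivariant under $O(3)$ and under reversal of $x$. So the first group gives tensors of type (i). The second gives tensors that are odd under $s\mapsto-s$ and equivariantly linear in a vector, which are of type (ii). To find the third we may take $a$ and $b$ constant. Then $u$ is harmonic for $g_\mu$, and the warped product and conformal change formulas give
\begin{align*}
Rc(e^{-4u}dx^2+e^{2u}g_\mu)=-6\,du^2,
\end{align*}
a multiple of a tensor of type (iii).

Lemma \ref{linear} now provides $k=k(x_0)$, smooth in $x_0$, with $Rc'(k)=-E$. We define $\hat G_\mu$ by adding $\mu^2k(x)$ to the rescaled metric at each $x$, and undoing the normalizations. The dependence of $k$ on $x$ affects the rescaled Ricci tensor only at order $\mu^3$. So the terms of order $0$, $1$ and $2$ in its expansion all vanish.

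\emph{\textbf{Step 3: Uniform estimates.}} Let $2\mu\le\lambda\le\delta_0$ and rescale the region $\{\lambda\le r\le2\lambda,\ |x-x_0|\le\lambda\}$ by $\lambda^{-1}$. For fixed $\mu/\lambda$ the metric has the form
\begin{align*}
ds^2+g_{\mu/\lambda}+\lambda Q_1+\lambda^2Q_2+O(\lambda^3).
\end{align*}
By \eqref{G} and \eqref{growth}, the $C^2$ norms of $Q_1$ and $Q_2$ and the constant in the remainder are bounded independently of $\mu/\lambda$. So is the curvature of $g_{\mu/\lambda}$ on this region. By Step 2 and Taylor's theorem in $\lambda$, the Ricci curvature is $O(\lambda^3)$. Scaling back proves property 1.

In the original coordinates the correction has components $\mu^2k(x;y/\mu)$, up to the normalizing powers of $e^{a}$. By \eqref{growth} these equal $k_\infty(x;y)+O(\mu r)$ for $r\ge3\mu$, with the corresponding derivative bounds. Properties 2--4 follow from this, \eqref{normal} and \eqref{G}.
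\end{proof}

\subsection{Inserting the model}

The curvatures of $g$ and $\hat G_0$ along $\gamma$ may differ by a large amount. A logarithmic cutoff prevents this difference from affecting the Ricci bound. Choose $\chi(r)\in[0,1]$ with $\chi=1$ for $r\le\delta^2$, $\chi=0$ for $r\ge\delta$, and
\begin{align*}
r|\chi'|+r^2|\chi''|\le C|\log\delta|^{-1}.
\end{align*}

\begin{prop}[Drilling]\label{drill}
Let $\eta>0$. If $\delta$ is small, and then $\mu$ is small depending on $\delta$, the data
\begin{align*}
\Sigma'=\Sigma\setminus\{r<2\mu\},\qquad g'=g+\chi\,(\hat G_\mu-g)
\end{align*}
define an $\eta$-modification. Properties 2 and 4 of Lemma \ref{model} hold for $g'$ on $\{r\le\delta\}$.
\end{prop}

\begin{proof}
First let $\mu=0$. Since $\hat G_0-g$ is smooth and $O(r^2)$, we have $g'-g=O(r^2)$, $\partial(g'-g)=O(r)$, and
\begin{align*}
\partial^2g'=(1-\chi)\,\partial^2g+\chi\,\partial^2\hat G_0+O(|\log\delta|^{-1}).
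\end{align*}
The Ricci tensor is affine in the second derivatives, and $|Rc(\hat G_0)|\le Cr$. Hence
\begin{align*}
Rc_{g'}=(1-\chi)Rc_g+O(\delta+|\log\delta|^{-1}).
\end{align*}
By property 3 this estimate persists on $\{\delta^2\le r\le\delta\}$ for small $\mu$. On $\{r\le\delta^2\}$ we have $|Rc_{g'}|\le C\delta^2$. This proves (c) of Definition \ref{mod}, and the same bounds give the last assertion of the proposition. Since $h_\mu\ge|dy|^2$, property 2 gives $h'\ge(1-C\delta)h$. This proves (a), and also the lower bound for $d_{h'}$ in (b).

For the upper bound, fix a fine finite net in $\Sigma^\circ\setminus\gamma$. Join its points pairwise by almost minimizing paths that avoid $\gamma$. These paths are unaffected when $\delta$ is small. Every point of $\Sigma'$ is within $h'$-distance $C\delta$ of the complement of $\{r<\delta\}$. On that complement $d_{h'}\le Cd_h$, as one sees by going around the tube. So the net is comparably fine for $d_{h'}$, and (b) follows.
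\end{proof}

\subsection{Bending and reflecting geodesics}

Two geodesic arcs \emph{overlap} if they are tangent at some point. Two compact arcs that do not overlap meet in finitely many points, which we call crossings.

\begin{lem}[Bending]\label{bend}
\begin{enumerate}
\item Let $B$ be a small ball centered at an interior point of an embedded geodesic arc $c$. Suppose $c_i\to c$ smoothly, and each $c_i$ is geodesic outside a fixed compact subset of $B$. Then there are $\varphi_i\to0$ in $C^\infty$, supported in $B$, such that $c_i$ is a geodesic of $(\Sigma,h,e^{\varphi_i}V)$.
\item Consider finitely many geodesic arcs, and a crossing that is interior to one branch $c$ which overlaps none of the others. By a fine modification of $V$ supported away from the other branches, we can move a short piece of $c$ off them, keeping $c$ a geodesic and leaving the rest of it unchanged.
\end{enumerate}
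\end{lem}

\begin{proof}
For the first claim, the geodesic equation for $e^{4\varphi_i}V^4h$ says that $2\nabla^\perp\varphi_i$ equals the curvature vector of $c_i$, both taken for $V^4h$. That vector tends to zero smoothly. Take $\varphi_i$ linear on the normal discs of $c_i$ with this gradient, multiplied by a fixed cutoff.

For the second claim, note that the unit tangent bundle has dimension $7$, while the vectors whose geodesic meets a given curve form a smooth image of a $5$-manifold. So near the crossing, $c$ is a limit of geodesic arcs missing the other branches. Splice such an arc into $c$ inside two small balls that meet no other branch, and apply the first claim.
\end{proof}

We refer to the second operation as \emph{removing a crossing}. Suppose a broken geodesic has a corner with incoming and outgoing unit vectors $\xi_-$ and $\xi_+$. The corner is \emph{proper} if $\xi_+\ne\pm\xi_-$, and its \emph{axis} is then the line spanned by $\xi_-+\xi_+$.

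\begin{lem}[Reflection]\label{reflect}
Let $c$ be a broken geodesic that meets $\gamma$ only at a proper corner $o$, whose axis is tangent to $\gamma$. There is a fine modification, supported in a thin tube about $\gamma$ and a small ball about $o$, in which a short piece of $c$ around the corner is replaced by an embedded arc making $c$ an unbroken geodesic there. The tube and the ball can be taken arbitrarily small, and the new arc lies in the ball.
\end{lem}

\begin{proof}
Write $\xi_\pm=\cos\theta\,e\pm\sin\theta\,\omega_0$, where $e$ is tangent to $\gamma$, $\omega_0$ is normal to it, and $0<\theta<\pi/2$. For the model $P$ the conformal metric is $w^2(ds^2+h_1)$. The half-plane $\{\omega=\omega_0\}$ is totally geodesic and contains the geodesic
\begin{align*}
\dot s=\cos\theta,\qquad \dot r^2=w\,(w^2-\cos^2\theta).
\end{align*}
It comes in from $r=\infty$ with direction $\xi_-$, turns at the simple zero $w=\cos\theta$, and returns to $r=\infty$ with direction $\xi_+$.

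Drill along $\gamma$, with $\delta\to0$ and $\mu$ sufficiently small. By property 4 of Lemma \ref{model}, there are geodesics whose rescalings at $o$ converge to the model geodesic. Fix a large $\Lambda$. On the outgoing side these geodesics cross $r=\Lambda\mu$ with direction close to $\xi_+$. As long as the direction stays close to $\xi_+$, the radius grows at a definite rate. So by property 2, the direction changes on the way to $r=\delta$ by at most
\begin{align*}
C\int_{\Lambda\mu}^{\delta}(1+\mu r^{-2})\,dr\ \le\ C(\delta+\Lambda^{-1}).
\end{align*}
As $\Lambda$ is arbitrary, the geodesics leave the tube at points tending to $o$ with directions tending to $\xi_+$. The same holds backwards with $\xi_-$. Outside the tube the metric is unchanged, so they converge smoothly to $c$ on two fixed short intervals, one on each side of the corner. There we splice them into $c$ by Lemma \ref{bend}. The new arc is embedded, because the coordinate $x$ is strictly monotone along it.
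\end{proof}

\section{Construction of the limit space}

\subsection{Closing up geodesics}

Parametrize geodesics so that their $h$-speed is $V^2$. This is the Hamiltonian flow of $\frac12(|p|_h^2-V^4)$ on its zero level, which we identify with the unit tangent bundle of $\Sigma^\circ$. The flow is complete, since $V\le Cd_h(\cdot,\partial\Sigma)$. It preserves the finite measure given by $V^4$ times the Liouville measure of $h$.

Call a unit vector $\xi$ \emph{typical} if its whole geodesic misses $\cP$ and its backward orbit accumulates at $\xi$. Almost every vector is typical. This follows from Poincar\'e recurrence and the fact that the vectors whose geodesic meets $\cP$ form a smooth image of a $6$-manifold.

The \emph{round part} of $\Sigma$ is the open set of points outside $\cP$ near which $h$ is the original metric of $S^4$ and $V=1$. Great circles in the round part are closed geodesics, and they will be our first mirrors.

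\begin{defn}\label{closable}
A unit vector $\xi$, with geodesic $c$, is \emph{closable} if there are $t_1,t_2>0$ and a point $z\in S^4$, different from $\pm c(t_1)$ and $\pm c(t_2)$, with the following properties.
\begin{itemize}
\item[(a).] Consider the path that arrives at $c(t_1)$ along $c$, follows the shortest great circle arcs to $z$ and then to $c(t_2)$, and leaves along $c$. Its three corners are proper.
\item[(b).] The two arcs, and the three great circles tangent to the axes of the corners, lie in the round part.
\end{itemize}
The union $\Gamma(\xi)$ of these five curves and of $c([0,\max\{t_1,t_2\}])$ is a \emph{certificate} for $\xi$.
\end{defn}

We will use the following properties.
\begin{itemize}
\item On the round $S^4$ with $\cP=\emptyset$, every vector is closable.
\item The closable vectors form an open set. A vector is closable if its forward orbit contains a closable vector.
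\item A vector stays closable under modifications supported away from its certificate.
\item The data $(t_1,t_2,z)$ may be varied in an open set. Thus the five curves can be made to miss given finitely many points, and to overlap neither each other nor given countably many geodesic arcs.
\item If $c$ is periodic we reduce $t_1,t_2$ modulo the period. So we may assume that the piece of $c$ in $\Gamma(\xi)$ does not overlap itself.
\end{itemize}

\begin{lem}[Closing]\label{close}
Let $\xi$ be a typical closable vector at $o$. Let $Z$ be a finite union of compact geodesic arcs, none overlapping the geodesic $c$ of $\xi$. After a fine modification supported away from $Z\cup\{o\}$, the vector $\xi$ is tangent to an embedded closed geodesic that misses $\cP$ and $Z\setminus\{o\}$.
\end{lem}

\begin{proof}
If $c$ is periodic, we remove its crossings with itself and with $Z$, always moving a branch of $c$ other than the one through $\xi$.

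Suppose $c$ is not periodic, and take $(t_1,t_2,z)$ as in Definition \ref{closable}. The backward orbit of $\xi$ accumulates at $\xi$, hence also at $\dot c(t_2)$. So there is $t_0<0$ such that (a) and (b) hold with $t_0$ in place of $t_2$. Then $c([t_0,t_1])$ and the two arcs through $z$ form a closed broken geodesic $\ell$ through $\xi$. It has three proper corners, and at each of them there is a closed geodesic tangent to the axis. We call these three circles the mirrors. Neither $\ell$ nor the mirrors meet $\cP$.

Vary $(t_0,t_1,z)$ slightly, so that the corners are distinct and outside $Z\cup\{o\}$, and so that the sides of $\ell$ and the mirrors overlap neither each other nor $Z$. Now remove all crossings involving $\ell$ or a mirror, without moving $Z$. We keep only the passage of $\ell$ through $\xi$ and the passage of each mirror through its own corner. Applying Lemma \ref{reflect} to the three disjoint mirrors in turn makes $\ell$ the required closed geodesic.
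\end{proof}

\subsection{Steering geodesics into a given open set}

Each application of Lemma \ref{close} supplies a new mirror, which need not lie in the round part. We use such mirrors to move closable vectors across $\Sigma$.

\begin{prop}\label{steer}
Suppose a static space has a closable vector, and let $U\subset\Sigma^\circ$ be open and non-empty. After a fine modification there is a closable vector based in $U$.
\end{prop}

\begin{proof}
A \emph{route} is a broken geodesic that starts in $U$ and consists of finitely many embedded segments. If $\zeta$ is the terminal unit vector of a route, then so is every nearby vector, for a nearby route with the same number of segments. To see this, perturb the segments successively from the last to the first. In doing so, the terminal direction of each earlier segment can be chosen freely in an open set.

Let a route end at $o$ with terminal vector $\zeta$, and let $n\ge2$. We say the route \emph{has order $n$} if there are unit vectors $\xi_0,\xi_1,\dots,\xi_n=\zeta$ at $o$ such that:
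\begin{itemize}
\item they are equally spaced along a great circle of the unit sphere in $T_o\Sigma$, with spacing $\theta\in(0,\pi/2)$ and $(n-1)\theta<\pi$;
\item $\xi_0$ and $\xi_1$ are closable.
\end{itemize}
If there is a closable vector at $o$, the route has some order. Indeed, take a closable $\xi_1\ne\pm\zeta$, divide the arc from $\xi_1$ to $\zeta$ into many equal steps, and continue it one step backwards to get $\xi_0$. Since $\Sigma^\circ$ is connected, there is a route ending at the base of a closable vector. By induction on the number of segments and on the order, it now suffices to prove the following.

\emph{Claim}: Given a route of order $n\ge3$, a fine modification produces a route of order $n-1$ with the same number of segments. Given a route of order $2$, a fine modification produces a route with the same number of segments, in which the initial vector of the last segment is closable.

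\emph{\textbf{Step 1: Choosing the curves.}} The pair $(\xi_0,\xi_1)$, with its base point, may be varied in an open set; the other $\xi_i$ and the route vary with it. By moving $\xi_1$, we arrange that $\xi_2$ is not tangent to the compact piece of the geodesic of $\xi_0$ in its certificate. This is an open condition. We may then take $\xi_1$ typical, and we denote its geodesic by $c$. Since $c$ has only countably many tangent directions at $o$, by moving $\xi_0$ we may assume that neither $\xi_0$ nor $\xi_2$ is tangent to $c$.

If $n=2$, let $\sigma$ be the last segment of the route, and let $Z$ be the union of the route and $\Gamma(\xi_0)$.

If $n\ge3$, let $\sigma$ be a very short geodesic arc arriving at $o$ with direction $\xi_2$. Let $o'$ be its initial point and $\xi_2'$ its initial vector. Choose $\zeta'$ at $o'$ close to $\zeta$, and a new route with terminal vector $\zeta'$. There are equally spaced vectors $\xi_1',\xi_2',\dots,\xi_n'=\zeta'$ at $o'$ close to $\xi_1,\dots,\xi_n$. In particular $\xi_1'$ is closable. Let $Z$ be the union of $\sigma$, the new route, $\Gamma(\xi_0)$ and $\Gamma(\xi_1')$. Note that $\zeta'\mapsto\xi_1'$ is a local diffeomorphism.

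In both cases we make the remaining choices generically, so that the pieces of $Z$ overlap neither $c$ nor each other. We also arrange that $o$ is not an endpoint of a piece, except of $\sigma$ and of the geodesic of $\xi_0$, and that it lies on none of the five curves of either certificate.

\emph{\textbf{Step 2: Reflecting.}} By Lemma \ref{close}, after a fine modification away from $Z$, the vector $\xi_1$ is tangent to an embedded closed geodesic $\gamma$ that misses $\cP$ and meets $Z$ only at $o$. We remove any additional passages of $Z$ through $o$ by Lemma \ref{bend}. This leaves routes and certificates valid.

The arc $\sigma$ followed by the geodesic of $\xi_0$ has a proper corner at $o$. Its axis is tangent to $\gamma$, because
\begin{align*}
\xi_2+\xi_0=2\cos\theta\ \xi_1 .
\end{align*}
Apply Lemma \ref{reflect}, with support meeting $Z$ only near this corner. Afterwards $\sigma$ continues as a geodesic into the old geodesic of $\xi_0$, and the five curves of $\Gamma(\xi_0)$ are still in the round part. So the initial vector of $\sigma$ is closable. This proves the claim for $n=2$. For $n\ge3$, both $\xi_1'$ and $\xi_2'$ are now closable, so the new route has order $n-1$.
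\end{proof}

\begin{cor}\label{step}
Under the assumptions of Proposition \ref{steer}, a fine modification produces an embedded $2$-sphere $S\subset U$ with the following properties. It has linking number $\pm1$ with the core of the last tube removed, and $0$ with the cores of all earlier tubes. After $S$ is added to $\cP$, there is still a closable vector.
\end{cor}

\begin{proof}
By Proposition \ref{steer} we may assume there is a typical closable vector $\xi$ at a point $o\in U$. Choose another closable vector $\xi'$ with a certificate $Z$ that misses $o$ and does not overlap the geodesic of $\xi$. Lemma \ref{close} gives an embedded closed geodesic $\gamma$ through $o$ that misses $Z\cup\cP$. Let $S$ bound a small normal $3$-disc of $\gamma$ at $o$, lying in $U$ and away from $Z$ and the earlier tubes. Drill along $\gamma$ with a tube so thin that it misses $S\cup Z$. Then $\xi'$ remains closable.
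\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\eta_j=2^{-j}\ep/4$ for $j\ge1$. Let $\Sigma_1$ be the round $S^4$, with $V=1$ and no protected spheres. Suppose $\Sigma_j$ has been constructed and has a closable vector, and denote its distance by $d_j$. Cover $\Sigma_j$ by finitely many balls of radius $1/j$, and apply Corollary \ref{step} in each of them in turn. We take the modifications so fine that the remaining balls still meet the interior, and that the final space $\Sigma_{j+1}$ is an $\eta_j$-modification of $\Sigma_j$. Thus each ball contains a new protected sphere.

By Definition \ref{mod}(b), the spaces $\Sigma_j$ converge to a compact space $X$ with $d_{GH}(X,S^4)\le\ep$. By (c), their Ricci eigenvalues lie in $[-\ep/4,3+\ep/4]$. Proposition \ref{fill} and a diagonal argument give the manifolds $M_i\to X$.

By (a), the inclusions $\Sigma_i\to\Sigma_j$, $i\ge j$, are uniformly Lipschitz. For each protected sphere $S$, so are the inclusions $S\to\Sigma_i$. By the Arzel\`a-Ascoli theorem, along one subsequence they converge to continuous maps
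\begin{align*}
\pi_j:X\to\Sigma_j,\qquad \iota_S:S\to X,
\end{align*}
and $\pi_j\circ\iota_S$ is the inclusion of $S$. By (b), $\pi_j$ changes distances by at most $\sum_{i\ge j}\eta_i$.

Take finitely many protected spheres. Their matrix of linking numbers with the corresponding cores is triangular, with diagonal entries $\pm1$. So their classes are linearly independent in $H_2(\Sigma_j;\Z)$ for large $j$. Applying $\pi_j$, we conclude that all the classes $(\iota_S)_*[S]\in H_2(X;\Z)$ are linearly independent.

Finally, let $p\in X$. For each $j$, the point $\pi_j(p)$ lies in one of the balls chosen at stage $j$. The sphere $S$ created in that ball satisfies
\begin{align*}
\iota_S(S)\subset B\Big(p,\ \frac2j+\sum_{i\ge j}\eta_i\Big).
\end{align*}
Hence every neighborhood of $p$ carries infinitely many of these classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We first check that the space $X$ above has dimension $4$ when $\ep$ is small. By Kitabeppu's theorem \cite{Kit}, the dimension is lower semicontinuous under measured Gromov-Hausdorff convergence of $RCD(K,N)$ spaces with $K$ and $N$ fixed. This applies to Ricci limit spaces with their limit measures, after passing to subsequences. Each $\Sigma_j$ is such a space of dimension $4$, so $X$ has dimension at most $4$. Since $X\to S^4$ as $\ep\to0$, it has dimension at least $4$ for small $\ep$.

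Now multiply $M_i$ by a fixed flat torus of dimension $k-4$ and a shrinking flat torus of dimension $m-k-2$, and rescale by a constant to get $|Rc|\le1$. The limit is a rescaling of $X\times T^{k-4}$. Each of its non-empty open subsets carries a non-zero class in the second homology of the whole space, so it is not contractible in that space. This proves the first assertion.

Suppose a non-empty open set $U$ lies in $\mathcal R$. For fixed $\beta>0$, it is covered by the countably many closed sets
\begin{align*}
F_{l,i}=\big\{p:\ d_{GH}(B(p,r),B_{\R^l}(0,r))\le\beta r\ \text{ for all }0<r\le1/i\big\},\qquad l\le m .
\end{align*}
By Baire's theorem one of them has an interior point. The intrinsic Reifenberg theorem \cite[Appendix 1]{ChCo97} states that, for $\beta$ small depending on $l$, such a point has a neighborhood homeomorphic to an $l$-manifold. This contradicts the first assertion.
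\end{proof}

\section{Discussion}

Theorem \ref{main} shows that a two-sided bound on the Ricci or Bakry-\'Emery Ricci tensor cannot by itself give a manifold structure to any part of a collapsed limit. A positive result for collapsed Einstein manifolds or Ricci shrinkers would have to use the exact equation, or additional hypotheses such as those of \cite{NZ16}.

We have not decided whether such limits can also be nowhere manifolds. In our examples each step costs an arbitrarily small but positive amount of Ricci curvature. Removing these errors would require a global linear theory for thin Schwarzschild tubes, as well as a replacement for Lemma \ref{bend}.

Two other cases remain. The construction uses a $4$-dimensional base and a $2$-torus, so it says nothing about $m=4$ or $m=5$. It also uses more and more tubes, and we do not know whether the conclusion can hold under \eqref{bound} for a sequence of metrics on one fixed manifold; for lower Ricci bounds, compare \cite{Zhou}.

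\begin{thebibliography}{99}

\bibitem{And90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429-445.

\bibitem{And92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67-82.

\bibitem{And06} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219-261.

\bibitem{BM00} S. V. Bolotin and R. S. MacKay, \emph{Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. 77 (2000), 49-75.

\bibitem{ChCo97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406-480.

\bibitem{ChN15} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension $4$ conjecture}, Ann. of Math. (2) 182 (2015), 1093-1165.

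\bibitem{CT06} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. 19 (2006), 487-525.

\bibitem{CN12} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. (2) 176 (2012), 1173-1229.

\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $RCD(K,N)$ spaces and applications to non-branching}, arXiv: 2009.07956.

\bibitem{EHNO} R. Emparan, T. Harmark, V. Niarchos and N. A. Obers, \emph{Essentials of blackfold dynamics}, J. High Energy Phys. 2010, no. 3, 063.

\bibitem{Fuk88} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988), 1-21.

\bibitem{Hintz} P. Hintz, \emph{Gluing small black holes along timelike geodesics I: formal solution}, arXiv: 2306.07409.

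\bibitem{HLW} S. Huang, Y. Li and B. Wang, \emph{On the regular-convexity of Ricci shrinker limit spaces}, J. Reine Angew. Math. 771 (2021), 99-136.

\bibitem{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025), 443-477.

\bibitem{Kit} Y. Kitabeppu, \emph{A sufficient condition to a regular set of positive measure on RCD spaces}, arXiv: 1708.04309.

\bibitem{LLW} H. Li, Y. Li and B. Wang, \emph{On the structure of Ricci shrinkers}, J. Funct. Anal. 280 (2021), 108955.

\bibitem{LW26} Y. Li and B. Wang, \emph{On the tangent flows of noncollapsed Ricci flow limit spaces}, arXiv: 2610.05204.

\bibitem{Nab20} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020), 104.

\bibitem{NZ16} A. Naber and R. Zhang, \emph{Topology and $\ep$-regularity theorems on collapsed manifolds with Ricci curvature bounds}, Geom. Topol. 20 (2016), 2575-2664.

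\bibitem{Ren} T. Ren, \emph{The regular set of Ricci limit spaces}, arXiv: 2610.41449.

\bibitem{SZ24} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. 232 (2024), 325-424.

\bibitem{Zhou} S. Zhou, \emph{Examples of Ricci limit spaces with infinite bubbles}, arXiv: 2611.33884.

\end{thebibliography}
\end{document}
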